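\documentclass[10pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sfT}{\mathsf T}
\newcommand{\sfk}{\mathsf k}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bla}{{\bm\lambda}}
\newcommand{\bmu}{{\bm\mu}}
\newcommand{\bnu}{{\bm\nu}}
\newcommand{\bb}{\mathbf b}
\newcommand{\one}{\mathbf 1}
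\newcommand{\rd}{\mathrm d}
\newcommand{\ri}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Adm}{Adm}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}

\title{Asymptotics of Littlewood--Richardson Coefficients:\\ A Variational Principle and Its Exact Surface Tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exponential growth, at scale $N^2$, of the Littlewood--Richardson coefficients of Young diagrams with $N$ rows and $O(N)$ columns. The limit is the value of a second order variational problem. As a consequence, the irreducible components of a tensor product of two representations of $GL_N$ satisfy a full large deviation principle. We compute the surface tension of this problem exactly, at every value of its three arguments, by a rigorous Bethe ansatz. It is given by a linear integral equation, and by elementary functions on the diagonal. One of its values is the entropy $\ln 108-2\sqrt3\ln(2+\sqrt3)$ of twelvefold symmetric square-triangle tilings, predicted by Widom and Kalugin.
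\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Littlewood--Richardson coefficients $c_{\bla\bmu}^{\bnu}$ are the structure constants of the Schur polynomials, $s_\bla s_\bmu=\sum_\bnu c_{\bla\bmu}^{\bnu}s_\bnu$. They are the multiplicities in a tensor product $V_\bla\otimes V_\bmu$ of irreducible representations of $GL_N$, and the intersection numbers of Schubert varieties in Grassmannians. The solution of Horn's problem, completed in \cite{KT}, tells us when they are nonzero.

Much less is known about their size. For Young diagrams with $N$ rows and $O(N)$ columns, the natural order of magnitude is $e^{\mathrm{const}\cdot N^2}$. The constant is known for Schur polynomials and for Kostka numbers, see \cite{BGH}. Guionnet and Huang \cite{GH} found it for skew Jack and Macdonald polynomials, and raised the same question for structure constants. That question has been open even for Schur polynomials, where the upper bound of \cite{BGH} is known to be sharp only at special shapes. In this article we answer it for Schur polynomials, at all shapes and with an explicit surface tension.

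\subsection{Hives and Surface Tension}
The vectors $e_1=(0,1)$, $e_2=(-1,-1)$, $e_3=(1,0)$ make $\bZ^2$ into a triangular lattice. For a function $h$ on a part of this lattice, set
\[
\nabla_kh(x)=h(x+e_k)-h(x),\qquad D_kh=\nabla_i\nabla_jh,\qquad \{i,j,k\}=\{1,2,3\}.
\]
The number $D_kh(x)$ involves the vertices of a unit rhombus, and we call it the \emph{slack} of that rhombus. A \emph{hive} is a real function with nonnegative slacks. Let $\Delta=\{0\le x\le y\le1\}$ and $\Delta_N=N\Delta\cap\bZ^2$. A hive on $\Delta_N$ has \emph{boundary} $(\bla,\bmu,\bnu)$ if
\[
h(0,i)-h(0,i-1)=\lambda_i,\qquad h(i,N)-h(i-1,N)=\mu_i,\qquad h(i,i)-h(i-1,i-1)=\nu_i .
\]
By \cite{KT,Buch}, $c_{\bla\bmu}^{\bnu}$ is the number of integer hives with this boundary and $h(0)=0$.

A \emph{continuum hive} is a Lipschitz function $H$ on $\Delta$ with $H(0)=0$ whose three distributional derivatives $\partial_{e_i}\partial_{e_j}H$ are nonnegative measures. Such a function is concave. We write $\cD H=(\cD_1H,\cD_2H,\cD_3H)$ for the densities of the absolutely continuous parts of these measures, indexed like the $D_k$.

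A \emph{profile} is a bounded nonincreasing function on $[0,1]$. The profile of $\bla=(\lambda_1\ge\dots\ge\lambda_N)$ is $[\bla](x)=\lambda_{\lceil Nx\rceil}/N$. Given three profiles, $\Adm(\lambda,\mu,\nu)$ is the set of continuum hives such that $H(0,t)$, $H(t,1)$, $H(t,t)$ have derivatives $\lambda(t)$, $\mu(t)$, $\nu(t)$.

For $s\in[0,\infty)^3$, the quadratic form
\[
Q_s=-\tfrac12\big(s_1\ell_1^2+s_2\ell_2^2+s_3\ell_3^2\big),\qquad \ell_1=x,\quad \ell_2=y-x,\quad \ell_3=y,
\]
has constant slacks $s$. Let $\cZ_n(s,\eps)$ be the set of integer hives $g$ on $\{0,\dots,n\}^2$ with $g(0)=0$ and $|\nabla_k(g-Q_s)|\le\eps n$ on every edge. We define the \emph{surface tension} and the \emph{entropy functional}, with the sign convention of \cite{GH}, by
\begin{equation}\label{e:sigma}
\sigma(s)=\lim_{\eps\to0}\limsup_{n\to\infty}\frac{\ln|\cZ_n(s,\eps)|}{n^2},\qquad \cE(H)=\iint_\Delta\sigma(\cD H)\,\rd x\,\rd y .
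\end{equation}
Finally, set
\begin{equation}\label{e:S}
\cS(\lambda,\mu,\nu)=\sup\{\cE(H):H\in\Adm(\lambda,\mu,\nu)\},\qquad \sup\emptyset=-\infty .
\end{equation}

\subsection{Large Deviations for Littlewood--Richardson Coefficients}

Our first theorem identifies the growth rate with \eqref{e:S}. All Young diagrams in it have at most $N$ rows.

\begin{theorem}\label{t:main1}
Let $\bla^{(N)},\bmu^{(N)}$ be Young diagrams with $O(N)$ columns, whose profiles converge in $L^1$ to $\lambda,\mu$.
\begin{enumerate}
\item For every profile $\nu$,
\begin{equation}\label{e:ball}
\lim_{\eps\to0}\limsup_{N\to\infty}\frac1{N^2}\ln\max_{\|[\bnu]-\nu\|_1\le\eps}c_{\bla^{(N)}\bmu^{(N)}}^{\bnu}=\cS(\lambda,\mu,\nu),
\end{equation}
and likewise with $\liminf$. The supremum in \eqref{e:S} is attained if $\Adm(\lambda,\mu,\nu)\ne\emptyset$.
\item Suppose that $\lambda,\mu,\nu$ are continuous, and that some $H\in\Adm(\lambda,\mu,\nu)$ has all $\cD_kH$ bounded below by a positive constant. If the profiles of $\bla^{(N)},\bmu^{(N)},\bnu^{(N)}$ converge uniformly to $\lambda,\mu,\nu$ and $|\bnu^{(N)}|=|\bla^{(N)}|+|\bmu^{(N)}|$, then
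\[
\lim_{N\to\infty}\frac1{N^2}\ln c_{\bla^{(N)}\bmu^{(N)}}^{\bnu^{(N)}}=\cS(\lambda,\mu,\nu).
\]
\item Sample $\bnu$ with probability proportional to $c_{\bla^{(N)}\bmu^{(N)}}^{\bnu}\dim V_\bnu$. Then $[\bnu]$ satisfies a large deviation principle in $L^1$ with speed $N^2$ and good rate function $\Sigma(\lambda)+\Sigma(\mu)-\Sigma(\nu)-\cS(\lambda,\mu,\nu)$, where
\[
\Sigma(\nu)=\iint_{0<x<y<1}\ln\Big(1+\frac{\nu(x)-\nu(y)}{y-x}\Big)\rd x\,\rd y .
\]
\end{enumerate}
\end{theorem}

The second statement concerns individual coefficients. Its hypotheses keep the triple away from Horn's inequalities, beyond which the coefficients vanish. The diagrams may have repeated rows.

\subsection{Exact Surface Tension}
Our second theorem computes $\sigma$. Let $\mathsf H$ be the Hardy space of functions on the unit disc with real, square summable Taylor coefficients. For $\phi\in(0,\pi)$ and $g\in\mathsf H$, define
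\[
\sfk(z)=\frac{1+z}{2(1-z)},\qquad (\cK_\phi g)(z)=\int_{-\phi}^{\phi}\sfk(ze^{\ri t})g(e^{\ri t})\frac{\rd t}{2\pi},\qquad m_\phi(g)=\int_{-\phi}^{\phi}g(e^{\ri t})\frac{\rd t}{2\pi}.
\]
Given $(\phi_1,\phi_2,\rho)\in(0,\pi)^2\times(0,1]$ and real \emph{sources} $(\alpha,\beta)$, consider the linear system
\begin{equation}\label{e:linear}
f(z)=\alpha+(\cK_{\phi_2}g)(\rho z),\qquad g(z)=\beta+(\cK_{\phi_1}f)(\rho z).
\end{equation}
By Lemma \ref{l:linear}, it has a unique solution in $\mathsf H\times\mathsf H$, given by a geometrically convergent series. We call $m_{\phi_1}(f),m_{\phi_2}(g)$ its \emph{masses}. By the same lemma, the sources are obtained from the masses by a symmetric matrix. We define $a,b,c$, as functions of $(\phi_1,\phi_2,\rho)$, by
\begin{equation}\label{e:abc}
\begin{pmatrix}\alpha\\ \beta\end{pmatrix}
=\begin{pmatrix}1+a+c&-c-\frac12\\[2pt] -c-\frac12&1+b+c\end{pmatrix}
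\begin{pmatrix}m_{\phi_1}(f)\\ m_{\phi_2}(g)\end{pmatrix}.
\end{equation}

\begin{theorem}\label{t:main2}
The function $\sigma$ is continuous and symmetric on $[0,\infty)^3$, and vanishes on its boundary. The map $(\phi_1,\phi_2,\rho)\mapsto(a,b,c)$ is a bijection from $(0,\pi)^2\times(0,1)$ onto $\{0<c<\min(a,b)\}$, and every point with $0<c=\min(a,b)$ is reached at $\rho=1$. If $(f,g)$ is the solution of \eqref{e:linear} with masses $(1,1)$, then
\begin{equation}\label{e:exact}
\sigma(a,b,c)=-\int_{-\phi_1}^{\phi_1}\int_{-\phi_2}^{\phi_2}\Big[\ln\big(1-\rho e^{\ri(t+t')}\big)+c\big(\ln\rho+\ri(t+t')\big)\Big]f(e^{\ri t})g(e^{\ri t'})\frac{\rd t'}{2\pi}\frac{\rd t}{2\pi}.
\end{equation}
\end{theorem}

By symmetry this determines $\sigma$ everywhere. On the diagonal, \eqref{e:linear} can be solved in closed form.

\begin{theorem}\label{t:main3}
Write $s\in(0,\infty)$ as $s=\sin(\pi/6-\gamma)/(\sqrt3\sin\gamma)$ with $0<\gamma<\pi/6$. Then
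\begin{align}\begin{split}\label{e:diag}
\sigma(s,s,s)&=(2+6s+6s^2)\ln\frac{6\sqrt3}{\sin6\gamma}+(1+6s+6s^2)\ln\tan\gamma\\
&\quad+(2+6s+3s^2)\ln\tan\Big(\frac\pi6-\gamma\Big)+(3s^2-1)\ln\tan\Big(\frac\pi6+\gamma\Big).
\end{split}\end{align}
In particular, for $s=1/\sqrt3$,
\begin{equation}\label{e:WK}
\frac{\sigma(s,s,s)}{2+\sqrt3}=\ln108-2\sqrt3\ln(2+\sqrt3)=0.120055\ldots
\end{equation}
\end{theorem}

Integer hives encode tilings by squares and equilateral triangles \cite{KTW,Pur,ZJ}. A periodic hive with mean slacks $(a,b,c)$ has, per lattice point, $a+b+c$ squares, two triangles of one family and $2(ab+bc+ca)$ of the other. The twelvefold symmetric phase is $a=b=c=1/\sqrt3$, where the tiling has $2+\sqrt3$ vertices per lattice point. So \eqref{e:WK} proves the value of the entropy per vertex predicted for this phase by Widom \cite{Wid} and Kalugin \cite{Kal}.

\begin{remark}
Replacing $\gamma$ by $\pi/6-\gamma$ in \eqref{e:diag} gives $\sigma(s,s,s)=3s^2\sigma(\frac1{3s},\frac1{3s},\frac1{3s})$. This is the symmetry expected from transposing the diagrams, which the proof does not use. With Lemma \ref{l:basic} it gives $\sigma(s,s,s)=o(s)$ as $s\to0$. Hence $\sigma$ is not concave, in contrast with lozenge tilings and with real hives. We do not know whether the maximizer in \eqref{e:S} is unique.
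\end{remark}

\subsection{Related works on the Asymptotics of Structure Constants}
The law of large numbers for the measure in Theorem \ref{t:main1}(3) is due to Bufetov and Gorin \cite{BG}. Belinschi, Guionnet and Huang \cite[Theorem 1.7]{BGH} bounded the left side of \eqref{e:ball} from above by tilting with Schur polynomials. They obtained a matching lower bound at the profiles where the optimal tilt exists and is nondegenerate. The largest coefficients of a given degree are studied in \cite{PPY,PS}. The Jack and Macdonald cases of the question in \cite{GH} are not treated here.

For \emph{volumes} of polytopes of real hives, which govern sums of random Hermitian matrices, Narayanan and Sheffield \cite{NS} proved a variational principle of the form \eqref{e:S}. Their work is the closest predecessor of Theorem \ref{t:main1}. Bounds and approximations for their surface tension appear in \cite{GN,Nar}. In our regime the slacks are of order one, so integer points are not counted by volume. The surface tension is a different function, and the Brunn--Minkowski inequality is not available.

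Widom \cite{Wid} found the Bethe equations of square-triangle tilings, and Kalugin \cite{Kal} solved their thermodynamic limit along a line; see also \cite{dGN}. These derivations take as given the solution that corresponds to the top eigenvalue and the condensation of its roots. For the six-vertex model such statements are proved in \cite{DKKMT}, and, with external fields, in the recent work \cite{BO} on alternating sign matrices.

\subsection{Ideas of the proofs}
As in \cite{CKP,NS,GH}, we cut the domain into small cells in which the limiting object is almost homogeneous. The difficulty is to glue the cells. Hives are not stable under maxima and minima, cutoffs create negative slacks, and so does taking integer parts. We absorb the errors of the cutoffs in an auxiliary hive, which has positive slack between the cells and is an integer inside them. It is built by discrete Legendre duality, in the spirit of \cite{Mur}. A rounding theorem of Karzanov \cite{Kar} then gives an integer hive that retains the contents of the cells. To impose an exact boundary, we move the sides by jeu de taquin, halving the remaining error at each step.

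To compute $\sigma$ we use a transfer matrix whose Bethe equations are of Widom's type. The roots are complex, so the convexity argument of Yang and Yang \cite{YY} does not apply. Our main observation is that the equations are strongly monotone on an explicit convex domain, and that the solution leaves this domain exactly when $c=\min(a,b)$. By the symmetry of $\sigma$, this is the whole range that we need. We identify the top eigenvalue by analytic continuation from a free fermion point, a strategy also used in \cite{DKKMT}. A deformation of contours turns the limiting equations into \eqref{e:linear}. On the diagonal we solve them by a uniformization, following Kalugin's idea.

\subsection{Organization of the paper}
Section \ref{s:setup} contains basic facts on hives. Section \ref{s:outline} derives Theorem \ref{t:main1} from three propositions, which are proved in Sections \ref{s:upper} and \ref{s:lower}. Section \ref{s:transfer} finds the top eigenvalue of the transfer matrix. Theorem \ref{t:main2} is proved in Section \ref{s:tension}, and Theorem \ref{t:main3} in Appendix \ref{s:diag}.

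\subsection{Notations}
Bold Greek letters are vectors of length $N$, and $\one=(1,1,1)$. We write $\Lip(h)=\max_k\|\nabla_kh\|_\infty$ for a lattice function. For a function of a continuous variable, $\Lip(H)=\max_k\|\partial_{e_k}H\|_\infty$ and $H_N(x)=N^2H(x/N)$. If $H$ is a continuum hive, then $H_N$ is a hive on $\Delta_N$. Conversely, the piecewise linear interpolation of a hive with $h(0)=0$ rescales to a continuum hive.

\section{Setup and Preliminary Results}\label{s:setup}

\subsection{Approximating Hives}
In a hive, $\nabla_kh$ is nondecreasing in the directions $e_i$ and $e_j$. On $\Delta_N$ this gives
\begin{equation}\label{e:sandwich}
\lambda_{y+1}\le\nabla_1h(x,y)\le\lambda_{y-x+1},
\end{equation}
and similarly in the other two directions. So $\Lip(h)$ is the largest modulus of a boundary entry. The same holds for continuum hives. The \emph{gaps} $\lambda_i-\lambda_{i+1}$, $\mu_i-\mu_{i+1}$, $\nu_i-\nu_{i+1}$ are each the sum of two slacks. The six affine symmetries of $\Delta$ preserve hives, and they permute the sides and the three types of slack.

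For $s\in[0,\infty)^3$ let $g_s=\sum_k\varphi_k\circ\ell_k$, where $\varphi_k(0)=0$ and $\varphi_k(t+1)-\varphi_k(t)=-\lfloor s_kt\rfloor$. This is an integer hive on $\bZ^2$ with $\Lip(g_s-Q_s)<\infty$. If $s$ is rational, its slacks are periodic with mean $s$. Any function with doubly periodic slacks of mean $s$ is the sum of $Q_s$, a linear function and a periodic function.

\begin{lemma}\label{l:cutoff}
Let $\chi_0,\dots,\chi_m$ be nonnegative functions with sum $1$ and with bounded first and second derivatives. If $h_0,\dots,h_m$ have slacks at least $\tau$, then $\sum_j\chi_j(x/n)h_j(x)$ has slacks at least
\[
\tau-C\max_j\big(n^{-1}\Lip(h_j-h_0)+n^{-2}\|h_j-h_0\|_\infty\big),
\]
where $C$ depends only on the $\chi_j$.
\end{lemma}
\begin{proof}
Let $u=h_j-h_0$ and $\chi=\chi_j(\cdot/n)$. Summing over the vertices $v$ of the rhombus,
\[
D_k(\chi u)(x)=\chi(x)D_ku(x)+u(x)D_k\chi(x)+\sum_v\pm(\chi(v)-\chi(x))(u(v)-u(x)).
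\]
Sum this over $j$ and add $D_kh_0(x)$.
\end{proof}

We use the following strengthening of the saturation theorem.

\begin{theorem}[Karzanov \cite{Kar}]\label{t:Kar}
Let $f$ be a real hive on a convex polygon that is a union of unit triangles. There is an integer hive on the same polygon that has the same increments as $f$
\begin{enumerate}
\item on every boundary edge on which the increment of $f$ is an integer, and
\item on every unit triangle on whose three edges the increments of $f$ are integers.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{l:smooth}
Let $H$ be a continuum hive with all $\cD_kH\ge\delta\ge0$. There are continuum hives $H^j$, smooth near $\Delta$, with $\cD_kH^j\ge\delta$, such that $H^j\to H$ uniformly, $\cD H^j\to\cD H$ almost everywhere, and $\limsup\Lip(H^j)\le\Lip(H)$. If the boundary profiles of $H$ are continuous, those of $H^j$ converge to them uniformly.
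\end{lemma}
\begin{proof}
Let $x_0$ be the center of $\Delta$. The function $(1-t)^{-2}H(x_0+(1-t)(x-x_0))$ is defined near $\Delta$, and its densities $\cD_k$ converge in $L^1$ to those of $H$ as $t\to0$. Convolve it with a smooth probability density at a scale much smaller than $t$, and subtract the value at $0$. Mollifications of a measure converge almost everywhere to the density of its absolutely continuous part, so a diagonal sequence has the first properties. The last one follows from the continuum form of \eqref{e:sandwich}, namely $\lambda(y)\le\partial_yH(x,y)\le\lambda(y-x)$, and from its two analogues.
\end{proof}

\subsection{Elementary Entropy Bounds}
Let $\fg(x)=(1+x)\ln(1+x)-x\ln x$. On a given index set of size at most $\kappa n^2$, the number of arrays of nonnegative integers with sum at most $Mn^2$ is bounded by
\begin{equation}\label{e:count}
\exp\big(n^2\kappa\,\fg(M/\kappa)\big),\qquad\text{and}\qquad\lim_{\kappa\to0}\kappa\,\fg(M/\kappa)=0 .
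\end{equation}
A hive on $\{0,\dots,n\}^2$ or on $\Delta_n$ is determined by its values on the left and top sides and by the array $D_2h$, which is indexed by unit squares. For integer hives with $h(0)=0$ and $\Lip(h)\le Mn$, there are $e^{O(n\ln n)}$ choices of these boundary values, and $\sum D_2h\le2Mn^2$ by telescoping.

\begin{lemma}\label{l:basic}
The function $\sigma$ is upper semicontinuous and nondecreasing in each variable, and $0\le\sigma(s)\le\fg(s_2)$.
\end{lemma}
\begin{proof}
Semicontinuity follows from $\cZ_n(s',\eps)\subset\cZ_n(s,\eps+C|s-s'|)$. For large $n$, the set $\cZ_n(s,\eps)$ contains $g_s$, and adding $g_{s'}$ injects it into $\cZ_n(s+s',2\eps)$. Its elements satisfy $\sum D_2g\le(s_2+2\eps)n^2$, so \eqref{e:count} gives the upper bound.
\end{proof}

In particular $\cE(H)$ is finite, since $\cD_2H$ is integrable.

\section{Outline of the proof of Theorem \ref{t:main1}}\label{s:outline}
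We state three propositions and deduce the theorem from them. Let $\cN_N(H,\eps,K)$ be the number of integer hives $h$ on $\Delta_N$ with $h(0)=0$, $\Lip(h)\le KN$ and $\|h-H_N\|_\infty\le\eps N^2$. Throughout, $\Delta'$ is a closed triangle in the interior of $\Delta$, and $\eta=1/(3R)$ for an odd positive integer $R$.

\begin{proposition}\label{p:upper}
For every continuum hive $H$ and every $K$,
\[
\lim_{\eps\to0}\limsup_{N\to\infty}N^{-2}\ln\cN_N(H,\eps,K)\le\cE(H).
\]
\end{proposition}

\begin{proposition}\label{p:lower}
Let $H$ be smooth near $\Delta$ with all $\cD_kH\ge\eta$, and let $\kappa>0$. For large $N$, let $f$ be a real hive on $\Delta_N$ that takes integer values on the boundary and equals $H_N$ on $N\Delta'$. Then there are at least
\[
\exp\Big(N^2\Big(\iint_{\Delta'}\sigma(\cD H-\eta\one)-\kappa\Big)\Big)
\]
integer hives $h$ with the boundary values of $f$ such that $|\nabla_k(h-H_N)|\le\kappa N$ at all points at distance at least $\kappa N$ from the complement of $N\Delta'$.
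\end{proposition}

\begin{proposition}\label{p:boundary}
There is $\eps_0=\eps_0(\Delta')>0$ with the following property. Let $h$ be a real hive on $\Delta_N$ with $h(0)=0$, slacks at least $\delta>0$ and boundary $\bb$. Let $\bb'=(\bla,\bmu,\bnu)$ consist of nonincreasing real vectors, with $\sum\nu_i=\sum\lambda_i+\sum\mu_i$ and $\|\bb-\bb'\|_\infty\le\eps_0\delta N$. Then there is a real hive $f$ with $f(0)=0$ and boundary $\bb'$ that equals $h$ on $N\Delta'$.
\end{proposition}

\subsection{Counting Hives near a Given Shape}

\begin{corollary}\label{c:local}
If $H$ is a continuum hive and $K>\Lip(H)$, then
\[
\lim_{\eps\to0}\limsup_{N\to\infty}N^{-2}\ln\cN_N(H,\eps,K)=\lim_{\eps\to0}\liminf_{N\to\infty}N^{-2}\ln\cN_N(H,\eps,K)=\cE(H).
\]
Consequently $\cE$ is upper semicontinuous under uniform convergence with bounded Lipschitz constants.
\end{corollary}
\begin{proof}
Only the lower bound remains. Fix $\eps,\kappa>0$. Take $H^j$ from Lemma \ref{l:smooth} and put $G=H^j+Q_{2\eta\one}$. At almost every point, $\cD H^j+\eta\one\ge\cD H$ for large $j$. By the monotonicity of $\sigma$ and Fatou's lemma, we can choose $\eta$ and then $j$ so that
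\[
\|G-H\|_\infty\le\eps/2,\qquad\Lip(G)<K,\qquad\iint_\Delta\sigma(\cD G-\eta\one)\ge\cE(H)-\kappa .
\]
Take the integer parts of the boundary entries of $G_N$. Restore the condition on the sums by adding one integer to all entries of $\bnu$ and $1$ to some initial entries. This changes each entry by $O(1)$.

Now apply Propositions \ref{p:boundary} and \ref{p:lower} to $G$. By \eqref{e:sandwich}, the resulting hives have $\Lip(h)\le KN$. If $\Delta'$ is close to $\Delta$ and $\kappa$ is small, the bound on their increments gives $\|h-G_N\|_\infty\le\eps N^2/2$, and there are at least $e^{(\cE(H)-3\kappa)N^2}$ of them.
\end{proof}

\begin{corollary}\label{c:sigma}
The function $\sigma$ is symmetric and continuous on $[0,\infty)^3$, and vanishes on its boundary.
\end{corollary}
\begin{proof}
Symmetry follows from Corollary \ref{c:local} with $H=Q_s$ and the symmetries of $\Delta$. Hence $\sigma(s)\le\fg(\min_ks_k)$, which gives vanishing and continuity at the boundary.

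Let $0<s_k<s'_k$ for all $k$. Take $H=\sum_k\varphi_k\circ\ell_k$, where $\varphi_k(0)=\varphi_k'(0)=0$ and $-\varphi_k''$ is smooth and periodic, has values in $[0,s_k']$ and mean $s_k$, and equals $s_k'$ on a fraction of the period close to $s_k/s_k'$. As the period tends to zero, $H\to Q_s$. The semicontinuity of $\cE$ gives
\[
\Big(1-\sum_k(1-s_k/s_k')\Big)\sigma(s')\le\sigma(s)\le\sigma(s').
\]
With monotonicity, this proves continuity in the interior.
\end{proof}

\subsection{Proof of Theorem \ref{t:main1}}
\emph{Upper bound.} By \eqref{e:sandwich}, the hives counted in \eqref{e:ball} have $\Lip(h)\le KN$ for a fixed integer $K$, and $\Adm(\lambda,\mu,\nu)$ is compact. So the supremum in \eqref{e:S} is attained. As $N\to\infty$ and $\eps\to0$, all limit points of the rescaled hives lie in $\Adm(\lambda,\mu,\nu)$. If this set is empty, the coefficients eventually vanish. Otherwise, cover it by finitely many open balls on which Proposition \ref{p:upper} holds up to a prescribed error. This gives the upper bounds in (1) and (2).

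\smallskip
\emph{Lower bound in (1).} Fix $\kappa>0$ and apply Corollary \ref{c:local} to a maximizer, enlarging $K$ if needed. There are $e^{O(N\ln N)}$ possible boundaries. Also, uniformly close concave functions with bounded slopes have derivatives that are close in $L^1$. So for large $N$ there are dominant weights $\bla',\bmu',\bnu'$, with entries bounded by $KN$ and profiles within $\kappa$ of $\lambda,\mu,\nu$ in $L^1$, such that $c_{\bla'\bmu'}^{\bnu'}\ge e^{(\cS-\kappa)N^2}$.

We pass from $\bla^{(N)}$ to $\max(\bla^{(N)},\bla')$ by adding vertical strips, and then to $\bla'$ by removing vertical strips. We do the same for $\bmu^{(N)}$. By Pieri's rule,
\[
V_{\bla'}\otimes V_{\bmu'}\subset V_{\bla^{(N)}}\otimes V_{\bmu^{(N)}}\otimes W,
\]
where $W$ is a tensor product of at most $8KN$ exterior powers of $\mathbb C^N$ or its dual, of total degree $d\le3\kappa N^2$. Thus $\dim W\le\binom{8KN^2}{d}$, and the weights of $W$ have $\ell^1$ norm at most $d$. The multiplicity of $V_{\bnu'}$ in $V_\bnu\otimes W$ is at most that of the weight $\bnu'-\bnu$ in $W$. Therefore
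\[
c_{\bla'\bmu'}^{\bnu'}\le\binom{8KN^2}{d}\max_{\|\bnu-\bnu'\|_1\le d}c_{\bla^{(N)}\bmu^{(N)}}^{\bnu}.
\]
Let $N\to\infty$ and then $\kappa\to0$.

\smallskip
\emph{Lower bound in (2).} Take a convex combination of a maximizer with the hive in the hypothesis, giving the latter a small weight. By Corollary \ref{c:sigma} and Fatou's lemma, we get $H\in\Adm(\lambda,\mu,\nu)$, $\delta>0$ and $\Delta'$ with $\cD_kH\ge\delta$ and $\iint_{\Delta'}\sigma(\cD H)>\cS-\kappa$. In Lemma \ref{l:smooth}, take $j$ so large that this inequality holds for $H^j$, and the boundary profiles of $H^j$ are uniformly within $\eps_0\delta/2$ of $\lambda,\mu,\nu$. For large $N$, Proposition \ref{p:boundary} gives a real hive with boundary $(\bla^{(N)},\bmu^{(N)},\bnu^{(N)})$ that equals $H^j_N$ on $N\Delta'$. Proposition \ref{p:lower}, with $\eta$ small, gives at least $e^{(\cS-2\kappa)N^2}$ integer hives with this boundary.

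\smallskip
\emph{Proof of (3).} By Weyl's formula, $\dim V_\bnu=\prod_{i<j}(1+(\nu_i-\nu_j)/(j-i))$. By dominated convergence, $N^{-2}\ln\dim V_\bnu\to\Sigma(\nu)$ whenever $[\bnu]\to\nu$ in $L^1$ with a uniform bound. The possible profiles lie in a compact subset of $L^1$, and there are $e^{O(N)}$ of them. So (1) gives the large deviation estimates for small balls, and compactness gives the full principle.\qed

\section{Large Deviation Upper Bound}\label{s:upper}

\begin{proof}[Proof of Proposition \ref{p:upper}]
Fix $\kappa>0$. By Alexandrov's theorem \cite[Section 6.4]{EG}, at almost every interior point $x$ the function $H$ has a second order Taylor expansion with quadratic part $Q_s$, where $s=\cD H(x)$. We may assume that $x$ is a Lebesgue point of $\sigma(\cD H)$. Choose $\eps_x>0$ with $\limsup n^{-2}\ln|\cZ_n(s,\eps_x)|\le\sigma(s)+\kappa$.

A hive is concave along each lattice line. So its increment on an edge lies between its mean increments over the next $m$ edges and over the previous $m$ edges of that line. Suppose that a hive is within $\eps'n^2$ of $Q_s$ plus an affine function on a box of side $2n$. Taking $m\approx\sqrt{\eps'}\,n$, we see that the increments of the two differ by $O_s(\sqrt{\eps'}\,n)$ on the concentric box of side $n$.

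Hence every sufficiently small square $B$ centered at $x$, of side $r$, has the following two properties.
\begin{enumerate}
\item We have $r^2\sigma(s)\le\iint_B\sigma(\cD H)+\kappa r^2$.
\item Fix a lattice box of side $n=\lfloor rN\rfloor-2$ in $NB$. If $\eps$ is small and $N$ is large, then any hive counted by $\cN_N(H,\eps,K)$ restricts on this box to a translate of an element of $\cZ_n(s,\eps_x)$, plus an integer affine function.
\end{enumerate}
By Vitali's covering theorem, finitely many disjoint squares of this kind cover $\Delta$ up to an area smaller than $\kappa$. On these squares the array $D_2h$ has at most $\exp(N^2(\cE(H)+\kappa+o(1)))$ possible values. On the rest it has at most $\exp(N^2\kappa\,\fg(2K/\kappa))$ values, by \eqref{e:count}. The boundary values contribute $e^{O(N\ln N)}$. Let $\kappa\to0$.
\end{proof}

\section{Large Deviation Lower Bound}\label{s:lower}

\subsection{An Auxiliary Hive}

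\begin{lemma}\label{l:psi}
There is an integer hive $\psi$ on $\bZ^2$, with $\psi-Q_{\eta\one}$ periodic, that has the following property. If $\mathfrak A,\mathfrak B\subset\bR^2$ are disjoint compact sets and $N$ is large, there is a real hive $\widetilde\psi$ on $\bZ^2$ such that $\widetilde\psi=\psi$ on $N\mathfrak A$ and $\widetilde\psi-Q_{\eta\one}$ is constant on $N\mathfrak B$.
\end{lemma}
\begin{proof}
For $p\in\bZ^2$ put $p_k=p\cdot e_k$. Any two of the $p_k$ are coordinates on $\bZ^2$. Let $W:\bZ^2\to\bR$ grow superlinearly and have nonnegative mixed second differences in each of these three coordinate systems. We claim that
\[
\psi^W(x)=\min_{p\in\bZ^2}\big(p\cdot x+W(p)\big)
\]
is a hive. Let $p$ and $p'$ be minimizers at $x+e_1+e_2$ and at $x$. In the coordinates $(p_1,p_2)$, set
\[
q=(\min(p_1,p_1'),\max(p_2,p_2')),\qquad q'=(\max(p_1,p_1'),\min(p_2,p_2')).
\]
Then $q+q'=p+p'$, $q_1+q_2'\le p_1+p_2$ and $W(q)+W(q')\le W(p)+W(p')$. Using $q$ at $x+e_1$ and $q'$ at $x+e_2$ gives $D_3\psi^W(x)\ge0$. The other two types are the same.

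Let $W_0(p)=R(p_1^2+p_2^2+p_3^2)/2$, whose mixed differences equal $R$, and let $\psi=\psi^{W_0}$. It takes integer values. The minimum over real $p$ equals $Q_{\eta\one}(x)$. It is attained at $p^*(x)$, where $p^*$ is a linear isomorphism that maps $3R\bZ^2$ into $\bZ^2$. Hence $\psi(x)-Q_{\eta\one}(x)=\min_pW_0(p-p^*(x))$ is $3R\bZ^2$-periodic.

Choose a smooth compactly supported $\chi$ equal to $0$ near $p^*(\mathfrak A)$ and to $1$ near $p^*(\mathfrak B)$. For $t\in\bZ^2$ with $\|t\|_\infty\le(3R-1)/2$, put $W_t(p)=W_0(p)+\chi(p/N)\,p\cdot t$. The added term has second differences $O(1/N)$, so $\psi^{W_t}$ is a hive for large $N$. Its first differences are $O(1)$, so the minimizers at $x$ stay within $O(1)$ of $p^*(x)$. Thus $\psi^{W_t}=\psi$ on $N\mathfrak A$ and $\psi^{W_t}=\psi(\cdot+t)$ on $N\mathfrak B$. Let $\widetilde\psi$ be the average of the $\psi^{W_t}$. Since $t$ runs over a centrally symmetric period cell, the average of $\psi(x+t)$ is $Q_{\eta\one}(x)$ plus a constant.
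\end{proof}

For small $r>0$ we fix a smooth $\chi^r:\bR^2\to[0,1]$, supported in $[r,1-r]^2$ and equal to $1$ on $[2r,1-2r]^2$. We call $[4r,1-4r]^2$ the \emph{core} of the unit square. By \eqref{e:count}, at most $e^{o_r(1)n^2}$ elements of $\cZ_n(s,\eps)$ have given increments on the core of their box. Here $o_r(1)\to0$ as $r\to0$, uniformly for bounded $s$, $\eps\le1$ and large $n$.

\subsection{Constant Slack Case}

\begin{proposition}\label{p:periodic}
Let $s\in[0,\infty)^3$ and $\kappa>0$. There is an integer hive $g_*$ on $\bZ^2$ whose slacks are periodic, with mean $s_*$ satisfying $|s_*-s|\le\kappa$, such that the following holds for infinitely many $N$. The slacks of $g_*$ are $N\bZ^2$-periodic, and there are at least $e^{(\sigma(s)-\kappa)N^2}$ integer functions $u$, supported in $[2,N-2]^2$, for which $g_*+u$ is a hive.
\end{proposition}
\begin{proof}
Choose $\eta$ and $r$ small in terms of $\kappa$. Then choose $\eps$ much smaller, and a rational $s'\in[0,\infty)^3$ with $|s'-s|\le\eps$. Put $g_*=g_{s'}+\psi$, so that $s_*=s'+\eta\one$. For infinitely many $n$ we have $|\cZ_n(s,\eps)|\ge e^{(\sigma(s)-\kappa/2)n^2}$. Let $N\le n$ be the largest multiple of the period of the slacks of $g_*$. Apply Lemma \ref{l:psi} with
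\[
\mathfrak A=[4r,1-4r]^2\cup\big([0,1]^2\setminus(r/4,1-r/4)^2\big),\qquad\mathfrak B=[r/2,1-r/2]^2\setminus(3r,1-3r)^2 .
\]
For $g\in\cZ_n(s,\eps)$ and $\chi=\chi^r(\cdot/N)$, consider $(1-\chi)g_{s'}+\chi g+\widetilde\psi$ on $\{0,\dots,N\}^2$. On a rhombus in $N\mathfrak B$, its slack is at least $\eta-C_r\eps\ge0$ by Lemma \ref{l:cutoff}. On any other rhombus, $\chi$ is identically $0$ or $1$. So this function is a hive.

Theorem \ref{t:Kar} gives an integer hive with the increments of $g_*$ near the boundary and those of $g+\psi$ on the core. Subtracting $g_*$ and a constant gives a function $u$ as required. It determines the increments of $g$ on the core, so the map $g\mapsto u$ is at most $e^{o_r(1)n^2}$ to one.
\end{proof}

In each cell of $N\bZ^2$ we may add to $g_*$ an independent choice of $u$. The result is a hive, because no rhombus meets two of the supports, and its increments stay at bounded distance from those of $Q_{s_*}$. Since $\kappa$ is arbitrary,
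\begin{equation}\label{e:liminf}
\liminf_{n\to\infty}n^{-2}\ln|\cZ_n(s,\eps)|\ge\sigma(s)\qquad\text{for every }\eps>0 .
\end{equation}

\subsection{Proof of Proposition \ref{p:lower}}
Let $G=H-Q_{\eta\one}$. We choose $r$, $\eps$ and $\ell$ small, in this order. Let $B_j$ be the squares of the mesh $\ell\bZ^2$ that lie in $\Delta'$. Let $s^j$ be a value of $\cD G$ on $B_j$ at which $\sigma$ is largest, and fix a lattice box of side $n=\lfloor\ell N\rfloor-2$ in $NB_j$.

For each $j$ choose an element of $\cZ_n(s^j,\eps)$. Translate it to this box and add an integer affine function that does not depend on the choice. By Taylor's formula, we can do this so that the resulting hive $g^j$ satisfies
\[
\Lip(g^j-G_N)\le2\eps n,\qquad\|g^j-G_N\|_\infty\le5\eps n^2 .
\]
Let $\chi_j$ be the copy of $\chi^r$ on $NB_j$. Apply Lemma \ref{l:psi}, taking for $\mathfrak A$ the union of the cores of the $B_j$, and for $\mathfrak B$ the complement in $\Delta$ of the copies of $(3r,1-3r)^2$. Set
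\[
\widetilde f=f+\widetilde\psi-Q_{\eta\one}+\sum_j\chi_j\,(g^j-G_N).
\]
A rhombus that meets the support of no $\chi_j$ lies in $N\mathfrak B$, and there $\widetilde f$ has the slack of $f$. Near the support of $\chi_j$ we have $\widetilde f=(1-\chi_j)G_N+\chi_jg^j+\widetilde\psi$. This has nonnegative slacks, exactly as in the proof of Proposition \ref{p:periodic}. So $\widetilde f$ is a hive, and its boundary increments are those of $f$.

Theorem \ref{t:Kar} gives an integer hive $h$ with the boundary values of $f$ and the increments of $g^j+\psi$ on the $j$-th core. By \eqref{e:liminf}, the number of distinct hives obtained in this way is at least
\[
\exp\Big(N^2\Big(\sum_j\ell^2\sigma(s^j)-o_r(1)-o(1)\Big)\Big)\ge\exp\Big(N^2\Big(\iint_{\Delta'}\sigma(\cD G)-\kappa\Big)\Big).
\]
On the cores, $\nabla_k(h-H_N)=O(\ell N)$. Let $x$ be at distance at least $\kappa N$ from the complement of $N\Delta'$. Each of the two cones $x\pm(\bZ_{\ge0}e_i+\bZ_{\ge0}e_j)$ contains a core at distance $O(\ell N)$ from $x$. The increment $\nabla_kh(x)$ lies between the values of $\nabla_kh$ on these two cores. Hence $\nabla_k(h-H_N)(x)=O(\ell N)$, which is at most $\kappa N$ for small $\ell$.\qed

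\subsection{Proof of Proposition \ref{p:boundary}}
We first move one side of a hive, at the cost of an uncontrolled but small change of another.

\begin{lemma}\label{l:jdt}
Let $h$ be a real hive with boundary $(\bla,\bmu,\bnu)$, and let $\bla'$ be a nonincreasing real vector. For some $\bnu'$ there is a real hive $h'$ with boundary $(\bla',\bmu,\bnu')$ and $\Lip(h'-h)\le5\|\bla-\bla'\|_\infty$.
\end{lemma}
\begin{proof}
By rational approximation, scaling and compactness, we may assume that all data are integers. Adding an affine function, we may assume that $h(0)=0$ and that all boundary entries are large and positive. Let $d=\|\bla-\bla'\|_\infty$. The diagram $(\lambda_i'-d)_i$ is obtained from $\bla$ by removing at most $2d$ vertical strips, and the shift by $d$ is undone by adding the linear function $d\,\ell_3$. So it suffices to remove one vertical strip, with $\Lip(h'-h)\le2$.

We use the bijection of \cite[Appendix]{Buch} with Littlewood--Richardson tableaux $T$ of shape $\bnu/\bla$ and content $\bmu$. In it, $h(i,k)$ is the number of boxes in the first $k$ rows that lie in $\bla$ or have an entry at most $i$. Number the boxes of the strip from top to bottom, which gives a tableau $S_0$. Move it by jeu de taquin through the entries $1$ of $T$, then through the entries $2$, and so on. Let $S_i$ be its position after the entries $i$.

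This is tableau switching, which preserves the Knuth classes of both tableaux \cite{BSS}. So $T$ becomes a Littlewood--Richardson tableau with the new inner shape and content $\bmu$; let $h'$ be its hive. Each $S_i$ has a decreasing reading word, so it is a vertical strip. The difference $(h-h')(i,k)$ is the number of boxes of $S_i$ in the first $k$ rows. A box that slides through a horizontal strip moves down by at most one row. Hence this difference changes by at most $1$ when $i$ or $k$ changes by $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:boundary}]
Let $\bb_j=2^{-j}\bb+(1-2^{-j})\bb'$ and $\tau_j=2^{-j-1}\delta$. The gaps of $\bb$ are at least $2\delta$, so those of $\bb_{j+1}$ are at least $2\tau_j$. Starting from $h_0=h$, we construct hives $h_j$ with boundary $\bb_j$ and slacks at least $\tau_j$, which vanish at $0$ and equal $h$ on $N\Delta'$.

The function $h_j-Q_{\tau_j\one}$ is a hive. The boundary of $Q_{\tau_j\one}$ has gaps $2\tau_j$, so subtracting it from $\bb_{j+1}$ leaves nonincreasing vectors. Fix a side $k\in\{1,2,3\}$ of $\Delta$. By Lemma \ref{l:jdt} and the symmetries of $\Delta$, we can correct the other two sides one after the other, each time disturbing only side $k$. Adding $Q_{\tau_j\one}$ back, we get a hive $h^{(k)}$ with slacks at least $\tau_j$. After adding a constant, it takes the values prescribed by $\bb_{j+1}$ on the two sides other than $k$. Moreover
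\[
N^{-1}\Lip(h^{(k)}-h_j)+N^{-2}\|h^{(k)}-h_j\|_\infty\le C\eps_0\tau_j .
\]
Let $\beta_k$ be the barycentric coordinate that vanishes on side $k$. Let $\chi:\Delta\to[0,1]$ be smooth, equal to $1$ on $\Delta'$ and to $0$ on $\partial\Delta$. With these functions evaluated at $x/N$, put
\[
h_{j+1}=\chi h_j+(1-\chi)\sum_k\beta_kh^{(k)}.
\]
It has the prescribed values on all three sides. By Lemma \ref{l:cutoff}, its slacks are at least $(1-C'\eps_0)\tau_j$, where $C'$ depends only on $\Delta'$. This is at least $\tau_{j+1}$ if $\eps_0\le1/(2C')$. The sequence $h_j$ converges geometrically, and its limit is the required hive.
\end{proof}

\section{Asymptotics for the Transfer Matrix}\label{s:transfer}

\subsection{Hives on a Cylinder}
Fix $n\ge3$, and consider an integer hive whose slacks are invariant under translation by $(n,0)$. For a given $k$, put $u_i=h(i-1,k-1)-h(i,k)$ and $v_i=h(i,k-1)-h(i,k)$. The slacks of types $1$ and $2$ between rows $k-1$ and $k$ are
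\[
a_i=u_{i+1}-u_i,\qquad b_i=v_i-v_{i+1}.
\]
Passing from $k$ to $k+1$ makes the replacement
\begin{equation}\label{e:step}
(u_i,v_i)\longmapsto(u_i+d_i,\ v_{i-1}+d_i),\qquad d_i=D_3h(i,k).
\end{equation}
So the sums $A$ and $B$ of the $a_i$ and the $b_i$ over a period do not depend on $k$.

A \emph{state} is a pair of $n$-periodic sequences $(a_i),(b_i)$ of nonnegative integers with sums $A,B$. A \emph{step} is an $n$-periodic sequence $d$ of nonnegative integers for which \eqref{e:step} leads to a state. Paths of steps correspond bijectively to hives modulo affine functions. For $0<w<1$, give a step the weight $w^{|d|}$, where $|d|=d_1+\dots+d_n$. Let $\sfT=\sfT_{n,A,B}(w)$ be the resulting matrix on states.

A transition is possible exactly when $a_i'+b_i'=a_i+b_{i-1}$ for all $i$. It determines $d$ up to a constant, so its total weight has the form $w^j/(1-w^n)$. The transition relation is a permutation followed by an equivalence relation. It is therefore the support of a doubly stochastic matrix, and all states are recurrent. Thus $\sfT$ is a direct sum of irreducible blocks, and the decomposition does not depend on $w$. By the Perron--Frobenius theorem, the spectral radius of each block is real analytic in $w\in(0,1)$. It is at least $1$, since the step $d=0$ is always allowed.

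\subsection{The Bethe Equations}
Let $E$ be the real Banach space of complex functions $X\in L^\infty[-\pi,\pi]$ with mean zero and $X(-t)=\overline{X(t)}$. The data are $a,b>0$, $w\in\bR$ and an odd real function $\omega\in L^\infty[-\pi,\pi]$. A \emph{solution} is a pair $X,Y\in E$ with $|w|\,\|e^X\|_\infty\|e^Y\|_\infty<1$ such that, for a constant $P$,
\begin{align}\begin{split}\label{e:Bethe}
(1+a)X(t)-\int_{-\pi}^\pi\ln\big(1-we^{X(t)+Y(t')}\big)\frac{\rd t'}{2\pi}&=P+\ri\omega(t),\\
(1+b)Y(t)-\int_{-\pi}^\pi\ln\big(1-we^{X(t')+Y(t)}\big)\frac{\rd t'}{2\pi}&=P+\ri\omega(t).
\end{split}\end{align}
Averaging either equation shows that $P$ is the real number
\begin{equation}\label{e:P}
P=-\iint\ln\big(1-we^{X(t)+Y(t')}\big)\frac{\rd t}{2\pi}\frac{\rd t'}{2\pi}.
\end{equation}
For $w=0$ the solution is $X=\ri\omega/(1+a)$, $Y=\ri\omega/(1+b)$. The basic estimate is
\begin{equation}\label{e:half}
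-\partial_z\ln(1-we^z)=\sfk(we^z)-\tfrac12,\qquad\Re\sfk(we^z)>0\quad\text{on the convex set }|we^z|<1 .
\end{equation}
Given a solution, we write the left sides of \eqref{e:Bethe} as $F_1(X(t))$ and $F_2(Y(t))$. The function $F_1$ is holomorphic on the convex set $|we^x|\,\|e^Y\|_\infty<1$, and $\Re F_1'>1/2$ there. Hence $|F_1(x)-F_1(x')|\ge|x-x'|/2$. The same holds for $F_2$.

\begin{lemma}\label{l:unique}
There is at most one solution. If there is one, then there is one for all nearby data $(a,b,w,\omega)$, and it depends real analytically on them.
\end{lemma}
\begin{proof}
Let $(U,V)$ be the difference of two solutions. Subtract the equations, pair them with $\overline U$ and $\overline V$, add, and take real parts. With norms in $L^2(\rd t/2\pi)$, \eqref{e:half} gives
\begin{align*}
0&\ge(1+a)\|U\|^2+(1+b)\|V\|^2-\frac12\iint|U(t)+V(t')|^2\frac{\rd t}{2\pi}\frac{\rd t'}{2\pi}\\
&=(\tfrac12+a)\|U\|^2+(\tfrac12+b)\|V\|^2 .
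\end{align*}
This proves uniqueness.

The left sides of \eqref{e:Bethe}, minus their means, define an analytic map from an open subset of $E^2$ to $E^2$. The same computation shows that its derivative is injective. Before the means are removed, the derivative is the sum of the invertible multiplication by $(F_1'(X),F_2'(Y))$ and an integral operator. The latter is compact on $L^\infty$, because its kernel $\sum_{j\ge1}w^je^{jX(t)}e^{jY(t')}$ is a norm convergent sum of kernels of rank one. So the derivative is Fredholm of index zero on $E^2$, hence invertible. The implicit function theorem applies.
\end{proof}

For $\omega(t)=t$, let $w_*(a,b)$ be the supremum of those $w$ for which a solution exists at every point of $[0,w]$. Then $w_*>0$. Also $w_*\le1$, because $X$ and $Y$ have mean zero. By Lemma \ref{l:unique} and compactness, there is no solution at $w_*$, the set
\[
\cU=\{(a,b,w):a,b>0,\ 0<w<w_*(a,b)\}
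\]
is open, and \eqref{e:P} defines an analytic function $P(a,b,w)$ on it.

\subsection{The Top Eigenvalue}

\begin{proposition}\label{p:top}
Let $(a,b,w)\in\cU$. If $n\to\infty$ with $A/n\to a$ and $B/n\to b$, then the spectral radius $\Lambda_n$ of $\sfT_{n,A,B}(w)$ satisfies $n^{-1}\ln\Lambda_n\to P(a,b,w)$.
\end{proposition}
\begin{proof}
Divide $[-\pi,\pi]$ into $n$ equal intervals. Let $\omega_n$ be equal on the $k$-th of them to its midpoint $\pi(2k-n-1)/n$. Then $\omega_n(t)\to t$ uniformly. By Lemma \ref{l:unique} and compactness, for large $n$ the data $(A/n,B/n,w',\omega_n)$ have a solution for every $w'\in[0,w]$. Its constant $P_n(w')$ is analytic in $w'$, and $P_n(w)\to P(a,b,w)$. We will show that $\Lambda=e^{nP_n}$ is the spectral radius, and we write $w$ for $w'$ from now on.

Since $F_1,F_2$ are injective, $e^X$ and $e^Y$ are constant on each interval. Call their values $\xi_k$ and $\zeta_k$. They satisfy $\prod\xi_k=\prod\zeta_k=1$ and $|w\xi_k\zeta_l|<1$. Put $L=n+A$ and $M=n+B$. Multiplying \eqref{e:Bethe} by $n$ and exponentiating gives
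\begin{equation}\label{e:BAE}
\xi_k^L=(-1)^{n-1}\Lambda\prod_l(1-w\xi_k\zeta_l),\qquad\zeta_k^M=(-1)^{n-1}\Lambda\prod_l(1-w\xi_l\zeta_k).
\end{equation}

\emph{The eigenvector.} For integer sequences with $p_{i+n}=p_i+L$ and $q_{i+n}=q_i-M$, define
\[
\Psi(p,q)=\sum_{\pi,\pi'\in\mathfrak S_n}\sgn(\pi)\sgn(\pi')\prod_{i=1}^n\xi_{\pi(i)}^{p_i}\zeta_{\pi'(i)}^{q_i}\prod_{1\le i\le l\le n}\big(1-w\xi_{\pi(i)}\zeta_{\pi'(l)}\big).
\]
Define $\Psi^-$ by the same formula without the factors $i=l$. Both are unchanged when a constant is added to $p$ or to $q$. Through $p_i=u_i+i$ and $q_i=v_i-i$, the states are the pairs with $p$ strictly increasing and $q$ strictly decreasing, modulo such constants. Let $(Sq)_i=q_{i-1}$. The step \eqref{e:step} becomes $(p,q)\mapsto(p+d,Sq+d)$.

Composing $\pi'$, or $\pi$, with a cycle of length $n$ and using \eqref{e:BAE}, we find
\begin{equation}\label{e:shift}
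\Psi^-(p,Sq)=\Lambda\Psi(p,q)=\Psi^-(S^{-1}p,q).
\end{equation}
In the first identity $\zeta^M$ supplies the factors with $l=n$, and in the second $\xi^L$ supplies those with $i=1$. It follows that $\Psi(Sp,Sq)=\Psi(p,q)$.

Let $1_i$ be the indicator of $i+n\bZ$. We claim that
\begin{equation}\label{e:vanish}
\sum_{t\ge0}w^t\,\Psi(p+t1_i,q+t1_i)=0\qquad\text{if }p_i=p_{i+1}\text{ or }q_i=q_{i-1}.
\end{equation}
By the invariance under $S$ we may take $1<i<n$. The geometric series removes the factor with indices $(i,i)$. The remaining factors are symmetric under the exchange of $\pi(i)$ and $\pi(i+1)$, and under that of $\pi'(i)$ and $\pi'(i-1)$. The signs then give \eqref{e:vanish}.

Now let $(p,q)$ be a state. Summing geometric series gives $\Psi^-(p,q)=\sum_{d\ge0}w^{|d|}\Psi(p+d,q+d)$. The pair $(p+d,q+d)$ fails to be a state exactly when one of the conditions
\[
d_i\ge d_{i+1}+(p_{i+1}-p_i),\qquad d_i\ge d_{i-1}+(q_{i-1}-q_i),\qquad i\in\bZ/n\bZ,
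\]
holds. Represent these conditions by arrows $i\to i+1$ and $i\to i-1$; along an arrow $d$ strictly decreases. Consider the sum over all $d$ that satisfy a given nonempty set of conditions. If the arrows contain a directed cycle, the sum is empty. Otherwise some $i$ has an outgoing arrow and no incoming arrow. Then $d_i$ is only bounded from below, by the larger of at most two positive thresholds, and the sum over $d_i$ vanishes by \eqref{e:vanish}. By inclusion and exclusion, we may restrict the sum for $\Psi^-(p,q)$ to those $d$ that lead to states. Applying this to $(p,Sq)$ and using \eqref{e:shift}, we get $\sfT\Psi=\Lambda\Psi$.

\emph{Identification.} At $w=0$ we have $\xi_k=e^{\ri\pi(2k-n-1)/L}$ and $\zeta_k=e^{\ri\pi(2k-n-1)/M}$. Then $\Psi$ is a product of two Vandermonde determinants, and equals a nonzero constant times
\[
\prod_{i<j}\sin\frac{\pi(p_j-p_i)}{L}\,\sin\frac{\pi(q_i-q_j)}{M}.
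\]
This is positive on all states. Divide $\Psi$ by the constant. For small $w>0$, $\Re\Psi$ is then a strictly positive eigenvector of $\sfT$, with the real eigenvalue $\Lambda$. So $\Lambda$ is the spectral radius of every block for small $w>0$. By analyticity, this remains true on the whole interval.
\end{proof}

\subsection{Relation with the Surface Tension}

\begin{proposition}\label{p:Legendre}
For $(a,b,w)\in\cU$,
\begin{equation}\label{e:Legendre}
P(a,b,w)=\max_{c\ge0}\big(\sigma(a,b,c)+c\ln w\big).
\end{equation}
The maximizer is $c(a,b,w):=w\,\partial_wP(a,b,w)$, which is nondecreasing in $w$.
\end{proposition}
\begin{proof}
Apply Proposition \ref{p:periodic} to $s=(a,b,c)$, and write $s_*=(a_*,b_*,c_*)$. Repeating one function $u$ in all cells gives a closed path of length $N$ for $\sfT_{N,a_*N,b_*N}$, of weight $w^{c_*N^2}$. Distinct functions give distinct paths. There are $e^{O(N)}$ states, so
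\[
e^{(\sigma(s)-\kappa)N^2}w^{c_*N^2}\le\Tr\sfT^N\le e^{O(N)}\Lambda_N^N .
\]
Let $N\to\infty$, using Proposition \ref{p:top}, and then $\kappa\to0$. This gives $P\ge\sigma(a,b,c)+c\ln w$.

For the converse, fix a large $n$, and let $A=\lfloor an\rfloor$, $B=\lfloor bn\rfloor$. There are a state and arbitrarily large $m$ such that the closed paths of length $m$ from this state have total weight at least $(\Lambda_n/2)^m$. Let $J$ be the sum of $|d|$ along a path. The paths with $J>Knm$ have total weight at most $w^{Knm/2}(1-\sqrt w)^{-nm}$. This is less than $8^{-m}$ for a suitable $K=K(w)$. So for some large $m$ and some $J\le Knm$, at least $(\Lambda_n/3)^mw^{-J}$ of the closed paths have this value of $J$.

These paths define hives on $\bZ^2$ whose slacks have periods $(n,0)$ and $(0,m)$, and mean $(A/n,B/n,c_n)$, where $c_n=J/(nm)$. Normalize them to agree on rows $-1$ and $0$. Their values on columns $-1$ and $0$ are then determined by $m$ slacks of type $2$, each at most $B$, and $m$ slacks of type $3$, with sum at most $J$. This leaves at most $(Cn^2)^m$ possibilities, and we keep the most frequent one.

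The difference of two remaining hives has periodic slacks, and vanishes on two adjacent rows and two adjacent columns. Its increment under either period is affine and vanishes on two parallel lines, so the difference is itself periodic. A rhombus meets at most three consecutive rows and three consecutive columns. We may therefore choose one of the remaining hives independently in each period cell, and the result is a hive. Hence
\[
\sigma(A/n,B/n,c_n)+c_n\ln w\ge n^{-1}\ln\Lambda_n-O(n^{-1}\ln n).
\]
Take a limit point of $c_n\in[0,K]$. By Proposition \ref{p:top} and the continuity of $\sigma$, this proves \eqref{e:Legendre}. So $P$ is convex in $\ln w$, and any maximizer is the slope of a supporting line. Since $P$ is differentiable, that slope is $w\,\partial_wP$.
\end{proof}

\section{Surface Tension and Proof of Theorem \ref{t:main2}}\label{s:tension}

\subsection{The Linear System}
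Let $\cC$ be the set of $g\in\mathsf H$ with $\Re g\ge0$ and $\Im g\ge0$ on the upper half of the disc. It is a closed convex cone, stable under $g\mapsto g(\rho\,\cdot)$. On the circle $\Re g$ is even and $\Im g$ is odd. So by Poisson's formula, it suffices to check the two inequalities almost everywhere on the upper half circle.

\begin{lemma}\label{l:linear}
The operator $\cK_\phi$ has norm at most $3/4$ and preserves $\cC$. The system \eqref{e:linear} has a unique solution, which is continuous in $(\phi_1,\phi_2,\rho)\in(0,\pi)^2\times(0,1]$ and lies in $\cC\times\cC$ if $\alpha,\beta\ge0$. The relation \eqref{e:abc} defines continuous functions $a,b,c$, and
\begin{equation}\label{e:wall}
c<\min(a,b)\quad\text{if }\rho<1,\qquad c=\min(a,b)\quad\text{if }\rho=1 .
\end{equation}
\end{lemma}
\begin{proof}
Write the indicator of $[-\phi,\phi]$ as $1/2$ plus a function of modulus $1/2$. We have $\sfk(z)=\frac12+\sum_{j\ge1}z^j$. So the first part contributes the constant $g(0)/4$ to $\cK_\phi g$, and the second contributes an operator of norm at most $1/2$. Thus the Neumann series for \eqref{e:linear} converges uniformly in the parameters. Its terms are continuous in them, because the operators are strongly continuous.

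Write $g(e^{\ri t})=g_1(t)+\ri g_2(t)$. We use $\sfk(e^{\ri x})=\frac\ri2\cot\frac x2$ and combine $t$ with $-t$. Since the integral over the full circle is $g(0)/2$, we obtain
\begin{equation}\label{e:cone}
(\cK_\phi g)(e^{\ri x})=\begin{cases}\displaystyle\int_0^\phi\frac{g_2(t)\sin t+\ri g_1(t)\sin x}{\cos t-\cos x}\frac{\rd t}{2\pi},&\phi<x<\pi,\\[12pt]
\displaystyle\frac{g(0)}2+\int_\phi^\pi\frac{g_2(t)\sin t+\ri g_1(t)\sin x}{\cos x-\cos t}\frac{\rd t}{2\pi},&0<x<\phi.\end{cases}
\end{equation}
The denominators are positive, so $\cK_\phi$ preserves $\cC$.

Consider the sources $(0,1)$, and let $(m_1,m_2)$ be the masses. Then $f$ and $g-1$ lie in $\cC$, and $f(0)=m_2/2$. Since $\Re f\ge0$,
\begin{equation}\label{e:masses}
m_2\ge\phi_2/\pi,\qquad0\le m_1\le f(0)=m_2/2 .
\end{equation}
Together with the same bounds for the sources $(1,0)$, this shows that the matrix from sources to masses has positive diagonal and positive determinant.

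This matrix is symmetric. Indeed, let $(\widetilde f,\widetilde g)$ be a second solution and $\rho<1$. Then
\[
\alpha\,m_{\phi_1}(\widetilde f)+\beta\,m_{\phi_2}(\widetilde g)=m_{\phi_1}(f\widetilde f)+m_{\phi_2}(g\widetilde g)-\iint\sfk(\rho e^{\ri(t+t')})\big(\widetilde f(e^{\ri t})g(e^{\ri t'})+f(e^{\ri t})\widetilde g(e^{\ri t'})\big)\frac{\rd t}{2\pi}\frac{\rd t'}{2\pi},
\]
with the integral over $|t|\le\phi_1$, $|t'|\le\phi_2$. The right side is symmetric in the two solutions. The case $\rho=1$ follows by continuity. So \eqref{e:abc} defines $a,b,c$, and $1+a+c>0$.

For the sources $(0,1)$, the first row of \eqref{e:abc} reads $(c+\frac12)/(1+a+c)=m_1/m_2$. By \eqref{e:masses} we get $c\le a$, with equality if and only if $\Re f(e^{\ri x})=0$ for almost all $x\in(\phi_1,\pi)$. If $\rho<1$, then $\Re f>0$ on the closed disc, so $c<a$. In the same way $c\le b$, strictly if $\rho<1$.

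Finally let $\rho=1$, and assume by symmetry that $\phi_1\ge\phi_2$. By \eqref{e:cone}, if $\Im g=0$ on the arc $(0,\phi_2)$, then $\Re\cK_{\phi_2}g=0$ on the arc $(\phi_1,\pi)$. If $\Re f=0$ on $(\phi_1,\pi)$, then $\Im\cK_{\phi_1}f=0$ on $(0,\phi_2)$. The Neumann series starts from $(f,g)=(0,1)$, which has both properties. So the solution has them, and $c=a$.
\end{proof}

\subsection{Linearizing the Bethe Equations}
Let $(a,b,w)\in\cU$, and let $(X,Y)$ be the solution with $\omega(t)=t$. From $F_1(X(t))=P+\ri t$ we see that $X$ is smooth and $2$-Lipschitz, with $X'=\ri/F_1'(X)$. The same holds for $Y$. Define
\begin{equation}\label{e:ends}
X(\pi)=r_1+\ri\phi_1,\qquad Y(\pi)=r_2+\ri\phi_2,\qquad\rho=we^{r_1+r_2}\in(0,1).
\end{equation}
The function $\Im X$ vanishes at $0$ and is strictly increasing, as $\Re F_1'>0$. It cannot reach $\pi$, because $\Im F_1(x)=(1+a)\pi$ when $\Im x=\pi$. So $\phi_1,\phi_2\in(0,\pi)$.

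\begin{lemma}\label{l:linearize}
The numbers attached to $(\phi_1,\phi_2,\rho)$ by \eqref{e:abc} are $a$, $b$ and $c(a,b,w)$. Let $(f,g)$ be the solution of \eqref{e:linear} with masses $(1,1)$, and let $\rd\mathsf m=f(e^{\ri t})g(e^{\ri t'})\,\rd t\,\rd t'/(2\pi)^2$ on $|t|\le\phi_1$, $|t'|\le\phi_2$. Then
\begin{equation}\label{e:Pw}
P=-\int\ln\big(1-\rho e^{\ri(t+t')}\big)\rd\mathsf m,\qquad\ln w=\int\big(\ln\rho+\ri(t+t')\big)\rd\mathsf m .
\end{equation}
Moreover, $w\|e^X\|_\infty\|e^Y\|_\infty=\rho$.
\end{lemma}
\begin{proof}
Define
\[
f(z)=F_1'(r_1+\ln z)=a+\tfrac12+\int_{-\pi}^\pi\sfk\big(wze^{r_1+Y(t')}\big)\frac{\rd t'}{2\pi},
\]
and define $g$ from $F_2$ in the same way. The function $f$ is holomorphic on the disc of radius $1/(we^{r_1}\|e^Y\|_\infty)\le1/\rho$. This disc contains the closed unit disc and the curve $e^{X-r_1}$.

Along the curve $X$ we have $\rd t=f(e^{X-r_1})\,\rd X/\ri$. We can deform this curve to the vertical segment with the same ends. For $\varphi$ holomorphic on a left half plane containing the curve, this gives
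\begin{equation}\label{e:deform}
\int_{-\pi}^\pi\varphi(X(t))\frac{\rd t}{2\pi}=\int_{-\phi_1}^{\phi_1}\varphi(r_1+\ri t)f(e^{\ri t})\frac{\rd t}{2\pi},
\end{equation}
and likewise for $Y$ and $g$. Applying \eqref{e:deform} to the integrals that define $f$ and $g$ shows that they solve \eqref{e:linear} with sources $(a+\frac12,b+\frac12)$. Taking $\varphi=1$ shows that their masses are $(1,1)$. This identifies $a$ and $b$. Applying \eqref{e:deform} to \eqref{e:P}, and to the conditions that $X$ and $Y$ have mean zero, gives \eqref{e:Pw}.

Next apply $w\partial_w$, denoted by a dot, to \eqref{e:Bethe}. Put $U=-\dot X$ and $V=1+\dot Y$, which have means $0$ and $1$. By \eqref{e:half},
\begin{align*}
F_1'(X(t))\,U(t)&=-\dot P-\tfrac12+\int_{-\pi}^\pi\sfk\big(we^{X(t)+Y(t')}\big)V(t')\frac{\rd t'}{2\pi},\\
F_2'(Y(t))\,V(t)&=1+b+\dot P+\int_{-\pi}^\pi\sfk\big(we^{X(t')+Y(t)}\big)U(t')\frac{\rd t'}{2\pi}.
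\end{align*}
The right sides are holomorphic functions $\widetilde f(e^{X(t)-r_1})$ and $\widetilde g(e^{Y(t)-r_2})$. We have $U\,\rd t=\widetilde f\,\rd X/\ri$ and $V\,\rd t=\widetilde g\,\rd Y/\ri$. The same deformation shows that $(\widetilde f,\widetilde g)$ solves \eqref{e:linear} with sources $(-\dot P-\frac12,\,1+b+\dot P)$ and masses $(0,1)$. Comparing with \eqref{e:abc} gives $c=\dot P$.

Finally, $g\in\cC$ by Lemma \ref{l:linear}. The identity $f(z)=a+\frac12+(\cK_{\phi_2}g)(\rho z)$ extends to the whole disc on which $f$ was defined, so $\Im f\ge0$ on its upper half. Hence $\Re X'=\Im F_1'(X)/|F_1'(X)|^2\ge0$ on $[0,\pi]$. So $\max\Re X=r_1$, and likewise $\max\Re Y=r_2$.
\end{proof}

\begin{lemma}\label{l:range}
Fix $a,b>0$. The map $w\mapsto c(a,b,w)$ is an increasing bijection from $(0,w_*)$ onto $(0,\min(a,b))$. The point $(a,b,\min(a,b))$ is given by \eqref{e:abc} for some parameters with $\rho=1$.
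\end{lemma}
\begin{proof}
Since $P$ is analytic at $w=0$, we have $c\to0$ as $w\to0$. Now let $w\uparrow w_*$. We claim that $\rho\to1$. If not, take a subsequence along which $\rho$ stays away from $1$ and the $2$-Lipschitz functions $X,Y$ converge uniformly. By the last statement of Lemma \ref{l:linearize}, the limit is a solution at $w_*$, which is impossible.

The norm of $f$ in $\mathsf H$ is bounded in terms of $a$ and $b$. Since $f(0)=a+1$, the integrals of $f$ against $\rd t/2\pi$ over the arc $[-\phi_1,\phi_1]$ and over its complement are $1$ and $a$. By the Cauchy--Schwarz inequality, $\phi_1$ stays in a compact subset of $(0,\pi)$, and so does $\phi_2$. Passing to a convergent subsequence and using \eqref{e:wall}, we get the second statement and $c\to\min(a,b)$. Being analytic, nondecreasing and nonconstant, $c(a,b,\cdot)$ is strictly increasing.
\end{proof}

\subsection{Proof of Theorem \ref{t:main2}}
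The first statement is Corollary \ref{c:sigma}. Let $\Theta=(0,\pi)^2\times(0,1)$, and let $\iota:\cU\to\Theta$ be the continuous map defined by \eqref{e:ends}. By Lemma \ref{l:linearize}, $(a,b,w)$ can be recovered from its image. So $\iota$ is injective, and its image is open by invariance of domain.

The image is also closed in $\Theta$. Suppose that $\iota(a_j,b_j,w_j)$ converges in $\Theta$, and let $c_j=c(a_j,b_j,w_j)$. By Lemma \ref{l:linear} and \eqref{e:Pw}, $(a_j,b_j,c_j,w_j)$ converges to some $(a,b,c,w)$ with $w>0$ and $0\le c<\min(a,b)$. By Lemma \ref{l:range}, there is $w'<w_*(a,b)$ with $c(a,b,w')>c$. For large $j$ we have $c(a_j,b_j,w')>c_j$, so $w_j<w'$. Thus $(a,b,w)\in\cU$, and its image is the limit point.

Since $\Theta$ is connected, $\iota$ is a bijection. With Lemma \ref{l:range}, this proves the statements on the map $(\phi_1,\phi_2,\rho)\mapsto(a,b,c)$. Proposition \ref{p:Legendre} gives $\sigma(a,b,c)=P-c\ln w$, and by \eqref{e:Pw} this is \eqref{e:exact} for $\rho<1$. Both sides of \eqref{e:exact} are continuous as $\rho\uparrow1$: the left side by Corollary \ref{c:sigma}, and the right side because $f$, $g$ and the logarithm converge in $L^2$.\qed

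\appendix
\section{Proof of Theorem \ref{t:main3}}\label{s:diag}
Take $\rho=1$ and $\phi_1=\phi_2=\phi=6\gamma$, and let $\Gamma=\{e^{\ri t}:|t|\le\phi\}$. The function
\[
z=\frac{\sin3(v-\gamma)}{\sin3(v+\gamma)}
\]
is a M\"obius function of $e^{6\ri v}$. It maps the strip $|\Re v|<\pi/6$ conformally onto the complement of $\Gamma$ in the sphere, and the right half of the strip onto the unit disc. The points $v=\gamma$, $-\gamma$, $\ri\infty$ go to $z=0$, $\infty$, $e^{\ri\phi}$. The points $\pm\pi/6+\ri y$ are the inner and outer sides of one point of $\Gamma$. Set
\[
f(z)=C\sin(v+\pi/6),\qquad C=\frac1{\sqrt3\sin\gamma}.
\]
Then $f(\infty)=s$, $f(0)=1+s$ and $C\cos\gamma=1+2s$. Near the ends of $\Gamma$ we have $f=O(|z-e^{\pm\ri\phi}|^{-1/6})$, so $f\in\mathsf H$.

The identity $\sin(\pi/3+\ri y)-\sin(\ri y)=\sin(\pi/3-\ri y)$ says that the jump of $f$ at $z\in\Gamma$ equals its inner value at $\bar z$. Let $m(\rd t)=f(e^{\ri t})\,\rd t/2\pi$ on $[-\phi,\phi]$. Cauchy's formula gives
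\[
f(z)=s+\int\frac{m(\rd t)}{1-ze^{\ri t}} .
\]
At $z=0$ this shows that $m$ has mass $1$. Hence $f=s+\frac12+\cK_\phi f$, and $(f,f)$ is the solution of \eqref{e:linear} with masses $(1,1)$. So $a=b=s$, and $c=s$ by \eqref{e:wall}.

Put $J=\int\ri t\,m(\rd t)$, which is real, and
\[
\Phi(z)=(1+s)\ln z-\int\ln(1-ze^{\ri t})\,m(\rd t),\qquad\text{so that}\qquad\rd\Phi=f\,\frac{\rd z}z .
\]
On the inner side of $\Gamma$ we have $\rd\Phi=2\pi\ri\,m(\rd t)$. So $\Phi(e^{\pm\ri\phi})=\Phi_0\pm\ri\pi$ with $\Phi_0$ real, and $\int\Phi(e^{\ri t})\,m(\rd t)=\int\Phi\,\rd\Phi/(2\pi\ri)=\Phi_0$. Formula \eqref{e:exact} becomes
\begin{equation}\label{e:sigmaJ}
\sigma(s,s,s)=\Phi_0-(1+s)J-2sJ=\Phi_0-(1+3s)J .
\end{equation}
From the definition of $\Phi$, along the negative axis,
\begin{equation}\label{e:Phiends}
\Re\Phi=(1+s)\ln|z|+o(1)\quad(z\to0),\qquad\Re\Phi=s\ln|z|-J+o(1)\quad(z\to-\infty).
\end{equation}

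The function $f\,\partial_v\ln z$ changes sign under $v\mapsto v+\pi$ and tends to zero as $\Im v\to\pm\infty$. Modulo $\pi$, its poles are $v_j^\pm=\pm\gamma+j\pi/3$ for $j=-1,0,1$. They are simple, with residues $\pm C\sin(v_j^\pm+\pi/6)$. By Liouville's theorem, the function is the corresponding combination of the $1/\sin(v-v_j^\pm)$. Integrating from $\ri\infty$, we get
\[
\Re\Phi-\Phi_0=C\sum_{j=-1}^1\sum_\pm\pm\sin\Big(v_j^\pm+\frac\pi6\Big)\ln\Big|\tan\frac{v-v_j^\pm}2\Big| .
\]
For $j=-1,0,1$, the numbers $C\sin(v_j^++\pi/6)$ are $-s$, $1+s$, $1+2s$, and the numbers $C\sin(v_j^-+\pi/6)$ are $-(1+s)$, $s$, $1+2s$. We have $|z|\sim3|v-\gamma|/\sin6\gamma$ as $v\to\gamma$, and $1/|z|\sim3|v+\gamma|/\sin6\gamma$ as $v\to-\gamma$. Write
\[
l=\ln\frac{6\sqrt3}{\sin6\gamma},\qquad t_0=\ln\tan\gamma,\qquad t_\pm=\ln\tan\Big(\frac\pi6\pm\gamma\Big).
\]
Comparing the constant terms with \eqref{e:Phiends} gives
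\begin{align*}
\Phi_0&=(1+s)\,l+s\,t_0+(1+2s)\,t_--(1+s)\,t_+,\\
-J-\Phi_0&=s\,l+(1+s)\,t_0-s\,t_-+(1+2s)\,t_+ .
\end{align*}
Substituting into \eqref{e:sigmaJ} yields \eqref{e:diag}. For $\gamma=\pi/12$ we have $s=1/\sqrt3$, $l=\frac12\ln108$, $t_0=t_-=-\ln(2+\sqrt3)$ and $t_+=0$, which gives \eqref{e:WK}.\qed

\begin{thebibliography}{99}
\bibitem{BGH} S. Belinschi, A. Guionnet, and J. Huang. Large deviation principles via spherical integrals. \emph{Probab. Math. Phys.} 3, 2022. arXiv:2004.07117.
\bibitem{BSS} G. Benkart, F. Sottile, and J. Stroomer. Tableau switching: algorithms and applications. \emph{J. Combin. Theory Ser. A} 76, 1996.
\bibitem{Buch} A. S. Buch. The saturation conjecture (after A. Knutson and T. Tao), with an appendix by W. Fulton. \emph{Enseign. Math.} 46, 2000.
\bibitem{BG} A. Bufetov and V. Gorin. Representations of classical Lie groups and quantized free convolution. \emph{Geom. Funct. Anal.} 25, 2015.
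\bibitem{BO} A. Bufetov and E. Obukhov. The limit shape of uniform alternating sign matrices. arXiv:2612.02173.
\bibitem{CKP} H. Cohn, R. Kenyon, and J. Propp. A variational principle for domino tilings. \emph{J. Amer. Math. Soc.} 14, 2001.
\bibitem{dGN} J. de Gier and B. Nienhuis. Integrability of the square-triangle random tiling model. \emph{Phys. Rev. E} 55, 1997.
\bibitem{DKKMT} H. Duminil-Copin, K. K. Kozlowski, D. Krachun, I. Manolescu, and T. Tikhonovskaia. On the six-vertex model's free energy. \emph{Comm. Math. Phys.} 395, 2022.
\bibitem{EG} L. C. Evans and R. F. Gariepy. \emph{Measure Theory and Fine Properties of Functions}. CRC Press, 1992.
\bibitem{GN} A. Gangopadhyay and H. Narayanan. On the randomized Horn problem and the surface tension of hives. arXiv:2410.12619.
\bibitem{GH} A. Guionnet and J. Huang. Asymptotics of symmetric polynomials: a dynamical point of view. arXiv:2409.04621.
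\bibitem{Kal} P. A. Kalugin. The square-triangle random-tiling model in the thermodynamic limit. \emph{J. Phys. A} 27:3599, 1994.
\bibitem{Kar} A. V. Karzanov. Integer concave cocirculations and honeycombs. In \emph{Integer Programming and Combinatorial Optimization}, Lecture Notes in Comput. Sci. 3064. Springer, 2004. arXiv:math/0401313.
\bibitem{KT} A. Knutson and T. Tao. The honeycomb model of $GL_n(\mathbb C)$ tensor products I: proof of the saturation conjecture. \emph{J. Amer. Math. Soc.} 12, 1999.
\bibitem{KTW} A. Knutson, T. Tao, and C. Woodward. The honeycomb model of $GL_n(\mathbb C)$ tensor products II: puzzles determine facets of the Littlewood--Richardson cone. \emph{J. Amer. Math. Soc.} 17, 2004.
\bibitem{Mur} K. Murota. \emph{Discrete Convex Analysis}. SIAM, 2003.
\bibitem{Nar} H. Narayanan. Hives from deformed GUE minor processes. arXiv:2607.04138.
\bibitem{NS} H. Narayanan and S. Sheffield. Large deviations for random hives and the spectrum of the sum of two random matrices. \emph{Ann. Probab.} 52, 2024. arXiv:2111.00421.
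\bibitem{PPY} I. Pak, G. Panova, and D. Yeliussizov. On the largest Kronecker and Littlewood--Richardson coefficients. \emph{J. Combin. Theory Ser. A} 165, 2019.
\bibitem{PS} I. Pak and D. Soskin. On the largest Littlewood--Richardson coefficient. arXiv:2608.03281.
\bibitem{Pur} K. Purbhoo. Puzzles, tableaux, and mosaics. \emph{J. Algebraic Combin.} 28, 2008.
\bibitem{Wid} M. Widom. Bethe ansatz solution of the square-triangle random tiling model. \emph{Phys. Rev. Lett.} 70:2094, 1993.
\bibitem{YY} C. N. Yang and C. P. Yang. One-dimensional chain of anisotropic spin-spin interactions I. \emph{Phys. Rev.} 150, 1966.
\bibitem{ZJ} P. Zinn-Justin. Littlewood--Richardson coefficients and integrable tilings. \emph{Electron. J. Combin.} 16, 2009.
\end{thebibliography}

\end{document}
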